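\documentclass[leqno,12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb,indentfirst}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\M}{\mathbb{M}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\st}{\mathfrak{st}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lc}{\mathsf{l}}
\newcommand{\rc}{\mathsf{r}}

\begin{document}

\title{Finitely presented simple Lie algebras\\ and the word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Boone--Higman conjecture for Lie algebras: a finitely generated Lie algebra over a field $K$ has solvable word problem if and only if it embeds in a finitely presented central simple Lie $K$-algebra. (Over an infinite field the word problem includes deciding linear dependence.) The same holds for associative algebras. We also show that the Lie algebra $[\M_d(L),\M_d(L)]$, where $d\geq5$ and $L$ is a purely infinite simple unital Leavitt path algebra, is finitely presented exactly when $K$ has characteristic zero.
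\end{abstract}

The Leavitt path algebra $L=L_K(E)$ of a finite graph is finitely presented, and it is often simple. Abrams and Funk-Neubauer \cite{AF}, and then Abrams and Mesyan \cite{AM}, used these algebras as a source of simple Lie algebras. They determined when $[\M_d(L),\M_d(L)]$ is simple, and found that the answer depends on the characteristic of $K$. It is natural to ask which of these Lie algebras inherit a finite presentation, and how rich a supply of finitely presented simple Lie algebras such a construction can give.

For groups, the second question is that of Boone and Higman \cite{BH}. They proved that a finitely generated group has solvable word problem if and only if it embeds in a simple \emph{subgroup of} a finitely presented group, and they asked whether the simple group can itself be finitely presented. The Higman--Thompson groups, which lie inside Leavitt algebras, have been the main tool; see \cite{BBMZ}, and see \cite{Kh,KT} for finite presentations of the full unit groups. For other kinds of algebras, theorems of the weaker type appear in \cite{EMN}. Embeddings of associative and Lie algebras in finitely presented algebras are treated in \cite{Bel,Kuk}, and embeddings in finitely generated simple algebras in \cite{BCM}. These results do not provide an algebra which is both simple and finitely presented.

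This article has two main results. In Theorem~\ref{assoc} we embed every finitely generated associative algebra with solvable word problem in a finitely presented purely infinite simple algebra. In Theorem~\ref{main} we prove that a finitely generated Lie algebra has solvable word problem if and only if it embeds in a finitely presented central simple Lie algebra. Both hold over every field, with the word problem understood as in Definition~\ref{wp}. Over a finite field this is the usual notion.

Several other results are obtained on the way. Theorem~\ref{LPA} answers the first question above for $d\geq5$: in positive characteristic these Lie algebras are never finitely presented. To remove this obstruction we construct, in Theorem~\ref{forest}, a finitely presented simple algebra of characteristic $p$ in which every element is a sum of commutators. Example~\ref{sharp} shows that over $\Q$ the hypothesis of Theorem~\ref{assoc} cannot be weakened to decidability of equality.

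Some of the ideas have earlier sources. Finite presentations of Steinberg Lie algebras were studied by Zelmanov and Zhang \cite{ZZ}, following the group case \cite{KM}; we include a proof of the case we need. The forest algebra combines Wagoner's sum rings \cite{Wag} with the monoidal description of Thompson's group $F$ \cite{FL}. The relations which force simplicity are modelled on \cite{Kum}. The recursion theorem is used as it is for tilings in \cite{DRS}. We also recall, although we cannot give a reference, that self-referential finitely presented algebras and Steinberg groups figure in recent work on the conjecture for groups. We claim no priority for that general strategy.

\section{Presentations of commutator Lie algebras}

Associative algebras are nonzero and unital, and tensor products are over the field $K$. An associative or Lie $K$-algebra is \emph{central simple} if it is simple after every extension of the field. Equivalently, it is simple and its centroid is $K$ \cite[Chapter X]{Jac}. For an associative algebra $R$, we write $[R,R]$ for the span of the commutators.

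\begin{theorem}[Theorem 1.13 from \cite{Her}]\label{Herstein}
Let $S$ be a simple ring which is not $4$-dimensional over its center. Then every proper Lie ideal of $\,[S,S]$ is central.
\end{theorem}

We use Hochschild homology $HH_*$ and cyclic homology $HC_*$ over $K$, for which see \cite{Lod}. Both are Morita invariant, and $HH_*(R\otimes R')\cong HH_*(R)\otimes HH_*(R')$. Moreover $HH_0(R)=R/[R,R]$, and $HC_1(R)$ is the cokernel of the map
$$B:HH_0(R)\to HH_1(R),\qquad [a]\mapsto[1\otimes a].$$

\begin{definition}
For $d\geq5$, the \emph{Steinberg Lie algebra} $\st_d(R)$ has generators $x_{ij}(a)$, where $1\leq i\neq j\leq d$ and $a\in R$. They are $K$-linear in $a$ and satisfy

(S1) $[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)$ when $i,j,k$ are distinct,

(S2) $[x_{ij}(a),x_{kl}(b)]=0$ when $j\neq k$ and $i\neq l$. \hfill$\Box$
\end{definition}

\begin{theorem}[Kassel and Loday \cite{KL}]\label{KL}
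The rule $x_{ij}(a)\mapsto aE_{ij}$ defines a surjection $\st_d(R)\to[\M_d(R),\M_d(R)]$. Its kernel is central and isomorphic to $HC_1(R)$.
\end{theorem}

\begin{lemma}\label{stfp}
If $R$ is finitely presented and $d\geq5$, then $\st_d(R)$ is finitely presented.
\end{lemma}

\begin{proof}
First let $R$ be free on a finite set. Let $\mathfrak h$ be generated by the $x_{ij}(w)$ for words $w$ with $|w|\leq2$, subject to (S1) and (S2) for pairs of words of total length at most $2$. It suffices to define $x_{ij}(w)\in\mathfrak h$ for all words, so that (S1) and (S2) always hold. Suppose this has been done for lengths and total lengths less than $n$, where $n\geq3$.

Let $w=uvv'$ have length $n$, with $u,v,v'$ nonempty, and let $i,j,l,k$ be distinct. By induction $x_{ij}(u)$ commutes with $x_{lk}(v')$, so the Jacobi identity gives
$$[x_{ij}(u),x_{jk}(vv')]=[x_{ij}(u),[x_{jl}(v),x_{lk}(v')]]=[x_{il}(uv),x_{lk}(v')].$$
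There are at least two ways to cut $w$ into two nonempty words, and at least three middle indices. The displayed equation says that the bracket is unchanged when both choices are changed. It is therefore independent of both, and we call it $x_{ik}(w)$. This gives (S1) in total length $n$ when neither word is empty.

Consider $[x_{ij}(u),x_{kl}(v)]$ with total length $n$ and $|u|\geq2$. Write
$$x_{ij}(u)=[x_{im}(u_1),x_{mj}(u_2)],$$
with $u_1,u_2$ nonempty and $m\notin\{i,j,k,l\}$. In the situation of (S2), both factors commute with $x_{kl}(v)$ by induction, which proves (S2). If instead $k=j$, $l\neq i$ and $v=1$, the bracket equals $[x_{im}(u_1),x_{ml}(u_2)]=x_{il}(u)$. The remaining case of (S1) is symmetric.

In general, let $R=F/(r_1,\dots,r_m)$ with $F$ free. Add the finitely many relations $x_{ij}(r_k)=0$ to $\st_d(F)$. By (S1), the set of $a\in F$ for which all the $x_{ij}(a)$ now vanish is an ideal. So the result is $\st_d(R)$.
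\end{proof}

\begin{corollary}\label{criterion}
If $R$ is finitely presented and $d\geq5$, then $[\M_d(R),\M_d(R)]$ is a finitely generated Lie algebra. It is finitely presented if and only if $HC_1(R)$ is finite dimensional.
\end{corollary}

\begin{proof}
A quotient of a finitely presented Lie algebra is finitely presented exactly when the kernel is finitely generated as an ideal. For a central kernel this means finite dimensional. Apply Theorem~\ref{KL} and Lemma~\ref{stfp}.
\end{proof}

\begin{proposition}\label{transfer}
Suppose there is a finitely presented central simple $K$-algebra $Z$ with $Z=[Z,Z]$. Then every finitely presented central simple $K$-algebra $R$ embeds, as a Lie algebra, in a finitely presented central simple Lie $K$-algebra.
\end{proposition}

\begin{proof}
Put $R'=R\otimes Z\otimes Z$ and $S=\M_5(R')$. These are finitely presented and central simple. Since $HH_0(Z)=0$, the tensor product formula gives $HH_0(R')=HH_1(R')=0$. Hence $S=[S,S]$ and $HC_1(R')=0$. By Corollary~\ref{criterion}, $S$ is finitely presented as a Lie algebra, and so is $S/K$.

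The Lie algebra $S/K$ is nonzero and perfect. By Theorem~\ref{Herstein}, applied after an arbitrary field extension, it is central simple. The map $r\mapsto(r\otimes1\otimes1)E_{11}$ embeds $R$ in $S/K$.
\end{proof}

\section{Commutators in Leavitt path algebras and forest algebras}

Our first goal is to find an algebra $Z$ as in Proposition~\ref{transfer}. We begin with Leavitt path algebras, using the notation of \cite{AM}. They are graded by giving edges degree $1$ and ghost edges degree $-1$.

\begin{theorem}[Theorem 4.4 from \cite{AC}]\label{AC}
Let $E$ be a finite graph without sources, and let $L=L_K(E)$. The homogeneous components of $HH_0(L)$ and $HH_1(L)$ are finite dimensional, and in each degree $m\neq0$ the two components have the same dimension. For $m>0$, the closed paths of length $m$, up to rotation, give a basis of the degree $m$ component of $HH_0(L)$.
\end{theorem}

\begin{theorem}\label{LPA}
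Let $E$ be a finite graph such that $L=L_K(E)$ is purely infinite simple, and let $d\geq5$. Then $[\M_d(L),\M_d(L)]$ is finitely presented if and only if $\,\mathrm{char}(K)=0$.
\end{theorem}

\begin{proof}
By Corollary~\ref{criterion}, we must decide when $B$ has finite dimensional cokernel. Removing sources preserves the Morita class of $L$ \cite[Section 1]{ALPS}, so we may assume that there are none.

Let $\partial$ be the derivation which multiplies each homogeneous element by its degree. The rule $a\otimes b\mapsto a\,\partial(b)$ induces a map $HH_1(L)\to HH_0(L)$, whose composite with $B$ is multiplication by $m$ in degree $m$. In characteristic zero, $B$ is therefore injective in each degree $m\neq0$, and so bijective by Theorem~\ref{AC}. Thus $HC_1(L)$ lies in degree $0$ and is finite dimensional.

In characteristic $p$, let $c$ be any positive power of a cycle. Then $[c^p]\neq0$, while $B[c^p]=p\,[c^{p-1}\otimes c]=0$. So $B$ fails to be injective, and hence to be surjective, in infinitely many degrees.
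\end{proof}

\begin{example}
The Leavitt algebra $L_K(n)$ is isomorphic to $\M_d(L_K(n))$ whenever $n-1$ divides $d-1$. So the simple Lie algebras $[L_K(n),L_K(n)]$ of \cite{AF}, for which $\mathrm{char}(K)$ divides $n-1$, are finitely generated but not finitely presented. On the other hand, let $L$ be as in Theorem~\ref{LPA}, with $\mathrm{char}(K)=0$ and $[1_L]$ of infinite order in $K_0(L)$. Then $[\M_5(L),\M_5(L)]$ is finitely presented, and it is simple by \cite[Corollary 24 and Theorem 36]{AM}. \hfill$\Box$
\end{example}

Closed paths thus prevent a Leavitt path algebra from serving as $Z$. We overcome this by replacing paths with forests.

\begin{definition}\label{Zdef}
Let $\mathrm{char}(K)=p>0$. Let $\Omega$ be a set of operation symbols: one of arity $0$, one of arity $1$, and $p$ of arity $2$. Write $|f|$ for the arity of $f$, and fix $b\in\Omega$ with $|b|=2$. Let $F$ be the free algebra on the letters $s_f,t_f,s'_f,t'_f$ $(f\in\Omega)$. Define an endomorphism $\sigma$ of $F$ by
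$$\sigma(y)=y',\qquad \sigma(y')=t_b\,y's_b\qquad(y=s_f\text{ or }t_f).$$
Let $\mathcal R$ be the finite set of relations
$$t_fs_g=\delta_{fg},\qquad \sum_f s_ft_f=1,\qquad \sigma(y)=\sum_f s_f\,\sigma^{|f|}(y)\,t_f,$$
where $y$ runs over all the free generators. The \emph{forest algebra} $Z$ is the quotient of $F$ by $\mathcal R$ and $\sigma(\mathcal R)$. \hfill$\Box$
\end{definition}

The first two families in $\mathcal R$ are the relations of the Leavitt algebra $L_K(p+2)$.

\begin{lemma}\label{Zcomm}
The algebra $Z$ is nonzero, and $Z=[Z,Z]$. The map $\sigma$ induces an endomorphism of $Z$ satisfying
\begin{equation}\label{rec}
\sigma(r)=\sum_f s_f\,\sigma^{|f|}(r)\,t_f\qquad\text{for all }r.
\end{equation}
\end{lemma}

\begin{proof}
Modulo $\mathcal R$, both sides of \eqref{rec} are homomorphisms on $F$, and they agree on generators. So \eqref{rec} holds for all $r\in F$, and in particular $\sigma^2(r)=t_b\sigma(r)s_b$ modulo $\mathcal R$. Thus $\sigma^2(\mathcal R)$ vanishes in $Z$, and $\sigma$ descends to $Z$.

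Modulo commutators, $s_frt_f$ equals $r$. So the linear map $\bar\sigma$ induced on $Z/[Z,Z]$ satisfies $\bar\sigma=1+\bar\sigma+p\,\bar\sigma^2$. The identity map of $Z/[Z,Z]$ is therefore zero.

Let $V$ have as basis the infinite sequences of closed terms (terms without variables) in the symbols $\Omega$. Let $s_f$ replace the first $|f|$ entries $\tau_1,\dots,\tau_{|f|}$ by the single entry $f(\tau_1,\dots,\tau_{|f|})$. Let $t_f$ undo this when the first entry begins with $f$, and give $0$ otherwise. For an operator $r$ on $V$, let $\sigma(r)$ fix the first entry and act as $r$ on the rest. The Leavitt relations and \eqref{rec} hold for these operators, and hence $\sigma^2(r)=t_b\sigma(r)s_b$. Sending $y'$ to $\sigma(y)$ therefore gives a representation of $F$ which is compatible with $\sigma$ and kills $\mathcal R$ and $\sigma(\mathcal R)$. So $Z\neq0$.
\end{proof}

A \emph{pattern} is a term built from $\Omega$ and a blank $*$. A \emph{forest} is a finite list of patterns. To a forest $\alpha$ we attach $[\alpha]\in Z$ by the rules
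$$[\ ]=1,\qquad[*,\beta]=\sigma([\beta]),\qquad[f(\tau_1,\dots,\tau_n),\beta]=s_f[\tau_1,\dots,\tau_n,\beta].$$
By \eqref{rec} we have $\sigma(r)s_f=s_f\sigma^{|f|}(r)$. If $\alpha$ has $n$ entries and contains $m$ blanks, induction on the number of its symbols now gives
\begin{equation}\label{slide}
[\alpha,\beta]=[\alpha]\,\sigma^m([\beta]),\qquad\sigma^n(r)\,[\alpha]=[\alpha]\,\sigma^m(r).
\end{equation}
In particular, appending blank entries does not change $[\alpha]$, and we identify forests which differ in this way. The same induction, using \eqref{slide}, shows that $[\alpha][\beta]$ comes from the forest obtained by substituting the entries of $\beta$, in order, for the blanks of $\alpha$. Each $\sigma^j(s_f)$ has the form $[\alpha]$.

\begin{theorem}\label{forest}
The forest algebra $Z$ is finitely presented and central simple, and $Z=[Z,Z]$.
\end{theorem}

\begin{proof}
The presentation of $Z$ is unchanged by field extension. By Lemma~\ref{Zcomm}, it suffices to show that each nonzero $r\in Z$ generates the unit ideal.

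Write $r$ as a linear combination of words in the elements $\sigma^j(s_f)$ and $\sigma^j(t_f)$. We first remove the letters $\sigma^j(t_f)$. If one occurs, some word ends in $\sigma^j(t_f)[\alpha]$. Suppose that entry $j+1$ of $\alpha$ is not a blank. Then \eqref{slide} shows that this product is $0$ or has the form $[\alpha']$, and we have removed one such letter.

Suppose instead that this entry is a blank, preceded by $i$ other blanks of $\alpha$. Since $\sum_g\sigma^i(s_g)\sigma^i(t_g)=1$, there is a $g$ with $r\sigma^i(s_g)\neq0$. Replacing $r$ by this product fills the blank with $g(*,\dots,*)$ and introduces no new letter $\sigma^j(t_f)$. We are then in the previous case.

So we may assume that $r=\sum c_i[\alpha_i]$, with distinct forests $\alpha_i$ and $c_1\neq0$. Choose a closed term $\tau$ with more symbols than any $\alpha_i$. Extend each $\alpha_i$ by infinitely many blank entries, and substitute $\tau$ for every blank. By size, the only subterms equal to $\tau$ are the substituted ones. So $\alpha_i$ can be recovered, and the resulting infinite sequences are distinct.

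It follows that for large $N$ we have $[\alpha_i][\tau]^N=[\gamma_i]$, where the $\gamma_i$ are lists of closed terms, any two of which differ at some common position. Each $[\gamma_i]$ is a word in the $s_f$, namely $\gamma_i$ written in prefix notation. None of these words is an initial segment of another. If $[\gamma_1]=s_{f_1}\cdots s_{f_n}$, we conclude that $t_{f_n}\cdots t_{f_1}\,r\,[\tau]^N=c_1$.
\end{proof}

\begin{corollary}\label{Lie-transfer}
Over any field, every finitely presented central simple associative algebra embeds, as a Lie algebra, in a finitely presented central simple Lie algebra.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{transfer}. In characteristic $p$, use the forest algebra. In characteristic zero, use the Weyl algebra $K\langle x,y\rangle/(yx-xy-1)$, which is central simple and satisfies $[y,x^{i+1}y^j]=(i+1)x^iy^j$.
\end{proof}

\section{Finitely presented simple associative algebras}

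We now turn to the embedding theorem for associative algebras. Recall that arithmetic in a finitely generated field is computable.

\begin{definition}\label{wp}
Let $A$ be a finitely generated associative or Lie $K$-algebra. We say that $A$ has \emph{solvable word problem} if $A\cong K\otimes_{K_0}A_0$, where $K_0$ is a finitely generated subfield, $A_0$ is a finitely generated $K_0$-algebra, and some algorithm decides whether a given finite list of elements of $A_0$ is linearly dependent. Elements are given as polynomials in the generators. \hfill$\Box$
\end{definition}

When $K$ is finite, this just says that equality in $A$ is decidable.

Fix a well-ordering of the words on a finite alphabet which is compatible with concatenation. A \emph{rule} $u\to f$ consists of a word $u$ and a linear combination $f$ of smaller words. A word is \emph{irreducible} for a set of rules if it contains none of their left sides. An \emph{ambiguity} is a word formed by two overlapping left sides, or by one containing another. It is \emph{resolvable} if its two reductions can be continued to a common result.

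\begin{theorem}[The Diamond Lemma \cite{Ber}]\label{diamond}
All ambiguities of a set of rules are resolvable if and only if the irreducible words form a basis of the algebra presented by the rules. In that case, an element of the free algebra vanishes in this algebra if and only if it can be reduced to $0$.
\end{theorem}

Let $A$ be generated by a finite ordered alphabet. Order words by length, and then lexicographically from the right. Call a word \emph{normal} if it is not equal in $A$ to a linear combination of smaller words. The normal words form a basis of $A$, and their subwords are normal. The \emph{standard rules} of $A$ send each minimal non-normal word to its expansion in this basis. They present $A$, and their ambiguities are resolvable by Theorem~\ref{diamond}. If linear dependence in $A$ is decidable, these rules can be computed.

Our plan is to present a simple algebra by infinitely many rules. Finitely many of its relations will simulate a Turing machine, and this machine will verify all the others. We first describe the simulation.

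Let $\Sigma$ be a finite alphabet. A \emph{machine} $M$ is a deterministic Turing machine with input alphabet $\Sigma$ and blank symbol $\square$, whose tape is infinite to the right. It has an initial state $q_M$, and a halting state $h$ with no instructions. Let $W_M$ be the set of words $w\square^n$, with $w$ a nonempty word in $\Sigma$ and $n\geq1$, such that on input $w$ the machine reaches $h$ while executing instructions only in the first $|w|+n$ squares.

\begin{definition}\label{Hdef}
The alphabet $\Gamma$ consists of three kinds of letters:
\begin{itemize}
\item the \emph{input letters}, namely $\square$, $\lambda$ and the elements of $\Sigma$;
\item the \emph{heads} $\rho,\rho_0,\rho_1$, and $q,\bar q$ for each state $q$ of $M$;
\item the \emph{cells} $\lc_{ab}$ and $\rc_{ab}$, where $a\in\Sigma\cup\{\square\}$ and $b$ is a tape symbol of $M$.
\end{itemize}
We order $\Gamma$ with $\rho$ least. The \emph{moves} are
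$$\square\rho\Rightarrow\rho_0\rc_{\square\square},\qquad
\square\rho_0\Rightarrow\rho_0\rc_{\square\square},\qquad
a\rho_i\Rightarrow\rho_1\rc_{aa}\quad(a\in\Sigma,\ i=0,1),$$
$$\lambda\rho_1\Rightarrow\lambda q_M,\qquad \lc_{ab}\,\bar q\Rightarrow q\,\rc_{ab},$$
together with the following. If $M$, reading $b$ in state $q$, writes $c$ and enters state $q'$, we include
$$q\,\rc_{ab}\Rightarrow\lc_{ac}\,q'\qquad\text{or}\qquad q\,\rc_{ab}\Rightarrow\overline{q'}\,\rc_{ac},$$
according as it goes right or left. Let $H_M$ be the algebra generated by $\Gamma$, in which the two sides of each move are equal and $h=0$. \hfill$\Box$
\end{definition}

Thus $\rho$ sweeps to the left, checks that it is reading a word $\lambda w\square^n$, and then runs $M$. The first index of each cell remembers the input. Moves preserve length, so the standard rules of $H_M$ can be computed from $M$.

\begin{lemma}\label{machine}
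The words $\lambda x\rho$ with $x\in W_M$ are zero in $H_M$. Every minimal non-normal word of $H_M$ which ends in a letter of $\,\Sigma\cup\{\square,\rho\}$ is one of these words.
\end{lemma}

\begin{proof}
Call a word obtained from $u$ by moves a \emph{descendant} of $u$, and write $\sim$ for the equivalence relation generated by the moves. The left sides of the moves are distinct, and no letter is both the first letter of one and the second letter of another. So different moves applicable to a word commute. Hence $u\sim u'$ if and only if $u$ and $u'$ have a common descendant. No move involves $h$ on its left side, so $u=0$ in $H_M$ exactly when a descendant of $u$ contains $h$. This gives the first claim. The normal words are the least members of the nonzero classes.

Let $u$ be normal. An input letter $a$ is never the second letter of either side of a move. So the class of $ua$ consists of the words $u'a$ with $u'\sim u$, and $ua$ is normal.

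Now consider $u\rho$. Write $u=u_1u_2$, where $u_2$ is the longest suffix consisting of input letters. A descendant $v_1$ of $u_1$ never ends in an input letter. A descendant $v_2$ of $u_2\rho$ begins with an input letter or with one of $\rho,\rho_0,\rho_1$. So no move crosses the boundary in $v_1v_2$, and the descendants of $u\rho$ are exactly these products. Since $u\neq0$, it follows that $u\rho=0$ only if $u$ ends in $\lambda x$ with $x\in W_M$.

The word $v_1u_2$ can be read off from $v_1v_2$ without knowing $u$. Delete the last head. If it is $\rho$, $\rho_0$ or $\rho_1$, replace every cell to its right by its first index. Otherwise, do this to every cell to the right of the last $\lambda$. As $v_1u_2$ is a descendant of $u$, we conclude that $u\rho\sim u'\rho$ implies $u\sim u'$. Since $\rho$ is the least letter, the least word in the class of $u\rho$ ends in $\rho$, and so it is $u\rho$ itself. Thus $u\rho$ is normal unless it is zero, and the second claim follows.
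\end{proof}

Until Theorem~\ref{assoc}, assume that $K$ is generated as a field by $c_1,\dots,c_r$, with $c_1=-1$. Let $\Lambda$ be an associative algebra, generated by a finite ordered set $X$, in which linear dependence is decidable.

Take three new letters $s,t,z$, and put
$$s_i=z^{4-i}s,\qquad t_i=tz^i\qquad(i=1,2,3).$$
Let $\Sigma$ consist of the symbols $\triangleleft,\oplus,\triangleright$ and a symbol $\hat y$ for each $y\in\{s,t,z,c_1,\dots,c_r\}$. To each of these we attach a $3\times3$ matrix over $K\langle s,t,z\rangle$:
$$\theta(\hat y)=\mathrm{diag}(1,y,1),\qquad\theta(\triangleleft)=E_{11}+E_{12},\qquad\theta(\triangleright)=E_{23}+E_{33},$$
$$\theta(\oplus)=E_{11}+E_{12}+E_{23}+E_{33}.$$
For $a\in\Sigma$, put $\pi(a)=\sum_{i,j}s_i\,\theta(a)_{ij}\,t_j$. This polynomial has degree at most $9$. Put $\pi(\square)=\pi(\rho)=1$, and extend $\theta$ and $\pi$ multiplicatively to words. None of this depends on a machine.

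Let $f=f_1+\dots+f_n$ be a sum of words in $s,t,z,c_1,\dots,c_r$. Its \emph{code} is the word $w=\triangleleft\,\hat f_1\oplus\cdots\oplus\hat f_n\,\triangleright$, where hats are placed on all letters. Multiplying the matrices gives $\theta(w)=fE_{13}$. Therefore
\begin{equation}\label{code}
\pi(w)=s_1ft_3\quad\text{modulo the relations }t_is_j=\delta_{ij}.
\end{equation}

\begin{definition}\label{system}
Let $M$ be a machine, and list $X\cup\Gamma$ as $y_1,\dots,y_m$. Call a word \emph{plain} if its letters lie in $X\cup\Gamma\cup\{z\}$. Fix, computably in $M$, a list $w_1,w_2,\dots$ in which every plain word occurs infinitely often and $|w_k|\leq k$. Define a function $\psi$ on plain words by
$$\psi(\lambda)=\psi(z^4)=1,\qquad\psi(z^{10+i})=y_i\quad(1\leq i\leq m),$$
$$\psi(z^{k^2}w_k)=\psi(w_kz^{k^2})=1\quad(k\geq m+10),$$
and $\psi(u)=0$ otherwise. The system $\mathcal S_M$, on the alphabet $X\cup\Gamma\cup\{s,t,z\}$, has the following rules:

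(R1) the standard rules of $\Lambda$;

(R2) the standard rules of $H_M$;

(R3) $as\to s\,\pi(a)$, for $a\in\Sigma\cup\{\square,\rho\}$;

(R4) $tus\to\psi(u)$, for each plain $u$ such that $us$ is irreducible for (R1)--(R3). \hfill$\Box$
\end{definition}

Give the letters of $\Gamma$ weight $10$ and all other letters weight $1$. Order words by weight and then lexicographically from the right, extending the orders on $X$ and $\Gamma$. Every rule then replaces a word by smaller words.

The intervals $[k^2,k^2+k]$ are disjoint. Also, if $z^{k^2}u=w_kz^{k^2}$, then $u$ and $w_k$ are the same power of $z$. So for $k\geq m+10$ and plain $u$ with $|u|\leq k$,
\begin{equation}\label{test}
\psi(z^{k^2}u)=\psi(uz^{k^2})=\begin{cases}1&\text{if }u=w_k,\\0&\text{otherwise.}\end{cases}
\end{equation}

The rules of $\mathcal S_M$ can be listed effectively from $M$. Hence the set $P$ of pairs $(M,w)$ such that $\pi(w)$ can be reduced to $0$ by $\mathcal S_M$ is recursively enumerable. Kleene's recursion theorem \cite[Chapter 11]{Rog} says that for any recursively enumerable set $P$ of such pairs, some machine $M$ halts on exactly those $w$ with $(M,w)\in P$. We may therefore fix a machine $M$ such that
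\begin{equation}\label{fixed}
M\text{ halts on }w\quad\Longleftrightarrow\quad\pi(w)\text{ can be reduced to $0$ by }\mathcal S_M.
\end{equation}
Let $R$ be the algebra presented by $\mathcal S_M$.

\begin{lemma}\label{basis}
The irreducible words form a basis of $R$, and $\Lambda$ embeds in $R$.
\end{lemma}

\begin{proof}
We check the ambiguities. Those within (R1), and those within (R2), are resolvable. The letters of $X$ occur in no left side of (R2) or (R3). In all left sides, $t$ occurs only as the first letter and $s$ only as the last. So (R3) has no ambiguity with itself, and (R4) overlaps no rule. By its definition, (R4) has no inclusion ambiguities either.

What remains are the words $us$, where $u$ is a left side of (R2) ending in a letter of $\Sigma\cup\{\square,\rho\}$. By Lemma~\ref{machine}, we have $u=\lambda w\square^n\rho$, where $M$ halts on $w$, and (R2) reduces $us$ to $0$. On the other hand, repeated use of (R3) reduces $us$ to $\lambda s\,\pi(w)$. By \eqref{fixed}, this can be reduced to $0$ as well.

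So Theorem~\ref{diamond} applies. The normal words of $\Lambda$ are irreducible, so they remain linearly independent in $R$.
\end{proof}

\begin{lemma}\label{simple}
The algebra $R$ is central simple and purely infinite.
\end{lemma}

\begin{proof}
Let $f\neq0$. We show that $afb=1$ for some $a,b$. The argument uses only the basis of Lemma~\ref{basis}, so it also applies after any field extension. Expand $f$ in this basis. By (R4), no $t$ precedes an $s$ in an irreducible word. At each step below, $k\geq m+10$ is chosen larger than the lengths of all the words present.

Suppose some word of $f$ ends in $tv$, with $v$ plain. Choose $k$ with $w_k=v$, and multiply on the right by $z^{k^2}s$. By \eqref{test}, a word $utv'$ with $v'$ plain becomes $u$ if $v'=v$, and $0$ otherwise. A word $u$ not containing $t$ becomes the irreducible word $uz^{k^2}s$, which is too long to cancel with a word of the first kind. So the product is nonzero, and the largest number of letters $t$ in a word has dropped.

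Repeat this until no $t$ remains, and then multiply on the right by $zs$. Every word of $f$ now has the form $u_1s\cdots u_ns$, with the $u_i$ plain. Choose one with $n$ minimal, and let $c\neq0$ be its coefficient. If $w_k=u_1$, then by \eqref{test} left multiplication by $tz^{k^2}$ deletes the prefix $u_1s$ from the words which have it, and kills the others. After $n$ such steps we reach $c+f'$, where every word of $f'$ begins with a plain word followed by $s$.

Finally, take $e$ larger than the lengths of the words of $f'$, and choose $k$ with $w_k=z^e$. Then $tz^{k^2}f'=0$ and $tz^{k^2}z^es=1$. Hence $tz^{k^2}(c+f')z^es=c$, as required. Since $t_is_j=\delta_{ij}$, the algebra $R$ is not a division ring.
\end{proof}

\begin{lemma}\label{fp}
The algebra $R$ is finitely presented.
\end{lemma}

\begin{proof}
Let $\widehat R$ be generated by $X\cup\Gamma\cup\{s,t,z\}$, subject to the finitely many defining relations of $H_M$, the relations (R3), and
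$$t\lambda s=1,\qquad t_is_j=\delta_{ij}\quad(1\leq i,j\leq3),\qquad tz^{10+i}s=y_i\quad(1\leq i\leq m).$$
The displayed relations are instances of (R4), so there is a surjection $\widehat R\to R$. Moreover $\widehat R$ is generated by $s,t,z$. It thus suffices to show that if $f\in K\langle s,t,z\rangle$ vanishes in $R$, then it vanishes in $\widehat R$.

After multiplying by a nonzero scalar, we may assume that $f$ is a sum of words in $s,t,z,c_1,\dots,c_r$. Let $w$ be its code. By \eqref{code}, we have $\pi(w)=s_1ft_3$ in both algebras. So $\pi(w)$ vanishes in $R$, and by Theorem~\ref{diamond} and Lemma~\ref{basis} it can be reduced to $0$. By \eqref{fixed}, $M$ halts on $w$. Hence $w\square^n\in W_M$ for some $n$, and $\lambda w\square^n\rho=0$ in $H_M$. In $\widehat R$ we obtain
$$0=t\,(\lambda w\square^n\rho)\,s=t\lambda s\,\pi(w)=\pi(w).$$
Therefore $f=t_1\pi(w)s_3=0$ in $\widehat R$.
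\end{proof}

This gives the first main result.

\begin{theorem}\label{assoc}
Let $K$ be any field. Every finitely generated associative $K$-algebra with solvable word problem embeds unitally in a finitely presented, purely infinite, central simple $K$-algebra.
\end{theorem}

\begin{proof}
Write the algebra as $K\otimes_{K_0}\Lambda$, as in Definition~\ref{wp}, and construct $R$ from $\Lambda$ over $K_0$. By Lemmas~\ref{basis}, \ref{simple} and \ref{fp}, the algebra $K\otimes_{K_0}R$ has the required properties.
\end{proof}

\section{Lie algebras with solvable word problem}

We first show that the hypothesis of Theorem~\ref{assoc}, and its Lie counterpart, are necessary. The argument adapts Kuznetsov's classical one for simple groups (see \cite{BBMZ}).

\begin{lemma}\label{converse}
Every finitely generated subalgebra of a finitely presented central simple associative or Lie algebra has solvable word problem.
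\end{lemma}

\begin{proof}
Let $A$ be the finitely presented algebra. Choose a finitely generated subfield $K_0$ containing the coefficients of its relations and of the generators of the subalgebra. Then $A=K\otimes_{K_0}A_0$, where $A_0$ is finitely presented and central simple over $K_0$, and the subalgebra is obtained by extending scalars from a subalgebra of $A_0$. So it suffices to decide linear dependence in $A_0$.

The equations which hold in $A_0$ can be enumerated, and hence so can the linearly dependent lists. Fix $0\neq e\in A_0$. Let $\mathcal M$ be the algebra of operators generated by the multiplications of $A_0$. Then $A_0$ is a simple $\mathcal M$-module with endomorphism ring $K_0$. By the Jacobson density theorem, $a_1,\dots,a_n$ are independent if and only if there are $\mu_i\in\mathcal M$ with $\mu_i(a_j)=\delta_{ij}e$. So the independent lists can be enumerated too.
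\end{proof}

We can now prove the second main result.

\begin{theorem}\label{main}
Let $K$ be any field, and let $\g$ be a finitely generated Lie $K$-algebra. Then $\g$ has solvable word problem if and only if it embeds in a finitely presented central simple Lie $K$-algebra. The same equivalence holds for associative $K$-algebras.
\end{theorem}

\begin{proof}
Lemma~\ref{converse} gives one implication in both cases, and Theorem~\ref{assoc} gives the other for associative algebras.

Let $\g=K\otimes_{K_0}\g_0$ have solvable word problem. List the Lie monomials in the generators of $\g_0$, and keep each one which is independent of its predecessors. This gives an ordered basis of $\g_0$, in which the expansion of any element can be computed. By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials in this basis form a basis of the enveloping algebra $U(\g_0)$, and expansions in it can be computed by straightening. So the finitely generated algebra $U(\g)$ has solvable word problem.

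By Theorem~\ref{assoc}, $U(\g)$ embeds in a finitely presented central simple algebra $R$. By Corollary~\ref{Lie-transfer}, $R$ embeds in a finitely presented central simple Lie algebra. Since $\g\subseteq U(\g)$, the proof is complete.
\end{proof}

Over a finite field the statement takes exactly the form proposed by Boone and Higman.

\begin{corollary}
Let $K$ be finite. A finitely generated Lie $($respectively, associative$)$ $K$-algebra has decidable equality if and only if it embeds in a finitely presented simple Lie $($respectively, associative$)$ $K$-algebra.
\end{corollary}

\begin{proof}
One implication is part of Theorem~\ref{main}. For the other, the case $n=1$ of the argument in Lemma~\ref{converse} uses only simplicity.
\end{proof}

\begin{example}
Let $\g$ be given by finitely many generators and finitely many homogeneous relations. Each homogeneous component is computed by linear algebra over a finitely generated subfield, so Theorem~\ref{main} applies. Thus, over every field, every finitely presented positively graded Lie algebra lies in a finitely presented simple one. The theorem also applies to every finite dimensional Lie algebra. Finally, by Corollary~\ref{Lie-transfer}, the Lie algebras of Theorem~\ref{LPA} lie in finitely presented simple Lie algebras even when they are not finitely presented themselves. \hfill$\Box$
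\end{example}

We close by showing that, over an infinite field, decidability of equality is too weak a hypothesis for Theorem~\ref{assoc}, even if the center of the simple algebra is unrestricted.

\begin{example}\label{sharp}
Let $Y_0,Y_1$ be disjoint recursively enumerable sets of natural numbers which no recursive set separates. Enumerate them in steps $k=1,2,\dots$. Let $V_n$ be the $\Q[y]$-module generated by $a_n$ and $b_n$, with the relation $a_n=kb_n$ if $n$ enters $Y_0$ at step $k$, and the relation $y^ka_n=0$ if $n$ enters $Y_1$ at step $k$. Equality in $V_n$ is decidable uniformly in $n$, because a nontrivial equation $f(y)a_n+g(y)b_n=0$ is compatible with only finitely many values of $k$, which can be computed.

Put $V=\bigoplus_n(\Q d_n\oplus V_n)$. Let $F=\Q\langle x,y,\alpha,\beta\rangle$ act on $V$ by $xd_n=d_{n+1}$, $\alpha d_n=a_n$ and $\beta d_n=b_n$, with $y$ acting on $V_n$ as before and all other actions zero. The triangular algebra $\Lambda=\left(\begin{smallmatrix}F&V\\0&\Q\end{smallmatrix}\right)$ is finitely generated and has decidable equality.

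Suppose that $\Lambda$ lies in a finitely presented simple $\Q$-algebra $R$, with center $C$. The set $Y=\{n\mid a_n\in Cb_n\}$ is recursively enumerable, since centrality can be checked on generators. So is its complement: by the density theorem, $a_n\notin Cb_n$ if and only if some element of the multiplication algebra sends $b_n$ to $0$ and $a_n$ to $1$. Thus $Y$ is recursive, and it contains $Y_0$. If $n$ enters $Y_1$ at step $k$, then $a_n\neq0$ and $y^ka_n=0\neq y^kb_n$. As $C$ is a field, this gives $n\notin Y$. So $Y$ separates $Y_0$ from $Y_1$, a contradiction. \hfill$\Box$
\end{example}

\end{document}
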